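# The sharp smoothness threshold for Gaussian equivalence of ergodic diffusions, and Nussbaum's theorem in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a continuously observed $d$-dimensional ergodic diffusion with an unknown $\beta$-Hölder drift, $\beta>0$. We prove that it is asymptotically equivalent to Gaussian white noise, on neighbourhoods that estimators attain, if and only if $\beta>d/2-1$. This answers a question of Dalalyan and Reiß. The threshold is one derivative lower than in regression. Above it we also prove global equivalence with a two-stage Gaussian experiment. For periodic drifts we construct an exact variance-stabilising transform. The main tool converts a high-dimensional martingale into an exactly Gaussian, approximately sufficient statistic. It also shows that density estimation on $[0,1]^d$ is asymptotically equivalent to white noise if and only if $\beta>d/2$.

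## 1. Introduction and results

We write $\delta$ for Le Cam's deficiency and $\Delta$ for his distance. A *Gaussian shift* is an experiment in which one observes $m_\theta+\xi$, where $\xi$ is white noise on a Hilbert space. The total variation distance between two such laws is at most the distance between their means.

### Previous results

For Gaussian regression on a $d$-dimensional cube, equivalence with white noise holds exactly when $\beta>d/2$ (Brown and Low [3], Brown and Zhang [4], Reiß [15]).

For ergodic diffusions with $d\ge2$, the best result I know of is that of Dalalyan and Reiß [6]. For gradient drifts with strongly convex potential, they prove local equivalence on neighbourhoods of the size of the estimation error when
$$\beta>\tfrac12\Big(d-1+\sqrt{2(d-1)^2-1}\Big).$$
This bound grows like $1.21\,d$. They call the case of smaller $\beta$ "a challenging open problem". For $d=1$, global equivalence with compound or heteroskedastic experiments is known for $\beta>1/2$ [5, 6]. Global equivalence with a Gaussian shift has been blocked, even for $d=1$, by the lack of a variance-stabilising transform [6, 7].

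For density estimation on $[0,1]$, Nussbaum [13] proved equivalence with white noise for $\beta>1/2$; see also [2]. Ray and Schmidt-Hieber [14] found the exact rate for $1/2<\beta\le1$. They note that equivalence is expected for $\beta>d/2$ in dimension $d$, but requires different techniques.

### Setting

Let $\mathcal D_T$ be the experiment of observing the stationary solution of
$$dX_t=b(X_t)\,dt+dW_t,\qquad 0\le t\le T.$$
Its invariant density is $\mu_b$. We treat two settings together.

- **(T)** The state space is $\mathbb R^d/\mathbb Z^d$, and $A=A'$ is the whole torus, identified with $[0,1)^d$.
- **(R)** The state space is $\mathbb R^d$, with $A=[0,1]^d$ and $A'=[-1,2]^d$. Off $A$, the drift equals a known field $b^\circ$ with $|b^\circ(x)|\le L(1+|x|)$ everywhere and $x\cdot b^\circ(x)\le-|x|/L$ for $|x|\ge L$.

The parameter set $\Theta$ consists of all such drifts with $\|b\|_{C^\beta(A')}\le L$. They need not be gradients. The proofs work for any cube $A$, so (R) contains the local model of [6]. Throughout, $T$ is large and the constants $c,C>0$ do not depend on $T$ or on the drifts.

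For a weight $w>0$ on $A$, let $G_T(w)$ be the experiment of observing
$$Y=\sqrt w\,b+T^{-1/2}\xi\qquad\text{in }L^2(A;\mathbb R^d).$$
As in [6], define
$$U(b_0,\varepsilon,\eta)=\Big\{b\in\Theta:\ \|b-b_0\|_\infty\le\varepsilon,\ \ \sup_A|\mu_b/\mu_{b_0}-1|\le\eta\Big\}.$$
The critical smoothness is $\beta_*=\max(d/2-1,\,0)$.

### New results

**Theorem 1 (local equivalence).** *Let $\beta>\beta_*$, $b_0\in\Theta$, $T^{-1/2}\le\varepsilon\le1$ and $\eta\ge0$. Over $U(b_0,\varepsilon,\eta)$,*
$$\Delta\big(\mathcal D_T,G_T(\mu_{b_0})\big)\le C\rho,\qquad \rho=\big(\varepsilon^{1-\beta_*/\beta}+\sqrt T\,\varepsilon\eta\big)\log^5T .$$

Put $h_T=T^{-1/(2\beta+d)}$ and
$$\varepsilon_T=h_T^\beta\log^2T,\qquad \eta_T=T^{-1/2}h_T^{-\beta_*}\log^2T,\qquad r_T=h_T^{\beta-\beta_*}.$$
Up to logarithms, $\varepsilon_T$ and $\eta_T$ are the radii used in [6]. For these radii, $\rho\le 2r_T\log^9T\to0$ whenever $\beta>\beta_*$. In dimensions $2,3,4$, the required smoothness thus falls from about $1,\ 2.32,\ 3.56$ to $0,\ 1/2,\ 1$.

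**Theorem 2 (sharpness).** *Let $d\ge3$ and $0<\beta\le d/2-1$. Let $b_0\in\Theta$ satisfy $\|b_0\|_{C^\beta(A')}<L$. There are finite sets $\Theta_T\subset\Theta$, consisting of drifts $b_0+\nabla\phi$, over which*
$$\liminf_{T\to\infty}\ \inf_{\mathcal G}\ \Delta(\mathcal D_T,\mathcal G)>0.$$
*The infimum is over all Gaussian shifts indexed by $\Theta_T$. If $b_0$ is a gradient, then $\Theta_T\subset U(b_0,T^{-1/2},T^{-1/2})$. Moreover, over $\Theta$, $\liminf_T\delta(\mathcal D_T,G_T(w_0))>0$ for every constant $w_0>0$.*

Call an estimator $\hat b$ a *pilot* if it takes finitely many values in $\Theta$ and
$$\sup_{b\in\Theta}P_b\big(b\notin U(\hat b,\varepsilon_T,\eta_T)\big)\le Cr_T .$$

**Theorem 3 (global equivalence).** *Let $\beta>\beta_*$, and fix $0<w_0\le\frac14\inf_{b\in\Theta}\inf_A\mu_b$. Pilots exist in $\mathcal D_T$ and in $G_T(w_0)$. Given any pilot $\hat b$ in $G_T(w_0)$, let $\mathcal H_T$ be the experiment of observing first $Y^0$ from $G_T(w_0)$, and then $G_T(\mu_{\hat b(Y^0)}-w_0)$ with independent noise. Over all of $\Theta$,*
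$$\Delta(\mathcal D_T,\mathcal H_T)\le Cr_T\log^9T .$$

**Theorem 4 (variance stabilisation).** *In setting (T) there is an explicit map $\Phi$ from $\{b:\|b\|_\infty\le L\}$ to a Hilbert space, depending only on $d$ and $L$, such that*
$$\|D\Phi(b)g\|^2=\int|g|^2\mu_b .$$
*If $\beta>d/2$, then over all of $\Theta$ the distance between $\mathcal D_T$ and the Gaussian shift $\Phi(b)+T^{-1/2}\xi$ is at most $CT^{-(\beta-d/2)/(2\beta+d)}\log^4T$.*

**Theorem 5 (density estimation).** *Let $L>1$, and let $\mathcal F$ be the set of densities on $[0,1]^d$ with $\|f\|_{C^\beta}\le L$ and $f\ge1/L$. If $\beta>d/2$, the distance over $\mathcal F$ between an i.i.d. sample of size $n$ and the observation $2\sqrt f+n^{-1/2}\xi$ is at most*
$$Cn^{-(\beta-d/2)/(2\beta+d)}\log^5n .$$
*If $0<\beta\le d/2$, the sample is not asymptotically equivalent to any sequence of Gaussian shifts.*

For $d=1$, the exponent in Theorem 5 agrees with the lower bound in [14]. For diffusions with $\beta_*<\beta\le d/2$, we do not decide whether a single Gaussian shift can replace the two-stage experiment globally.

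### Method

The proof in [6] stops each part of the score martingale when it has collected its expected information, and fills any deficit with noise. The resulting Kullback–Leibler cost is linear in the fluctuation of the information. We instead correct the fluctuation on each time block by reweighting the later blocks, which has a quadratic cost. The corrections are triangular in a multiresolution basis, so large fine-scale fluctuations never act on the coarse part of the signal.

Triangular whitening, in a single non-sequential step, was used for random-design regression by Reiß [15]. Martingale embeddings like that of Section 7 were used for equivalence by Grama and Neumann [9], and for high-dimensional central limit theorems by Eldan, Mikulincer and Zhai [8]. Globalisation by sample splitting is due to Nussbaum [13].

## 2. Sequential whitening

Let $H$ be a finite-dimensional Euclidean space with subspaces $V_0\subset\dots\subset V_J=H$. Write $\Pi_j$ for the orthogonal projection onto $V_j$, and put $D_j=\Pi_j-\Pi_{j-1}$, with $\Pi_{-1}=0$. Fix numbers $1\le\kappa_0\le\dots\le\kappa_J$.

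Let $m=\lceil\log_2T\rceil$ and $\ell=1+\max(J,m)$. Split $[0,T]$ into consecutive intervals $I_1,\dots,I_{m+1}$, of lengths $t_i=2^{-i}T$ for $i\le m$ and $t_{m+1}=t_m\le1$.

Under a probability $P$, let $M$ be a continuous $H$-valued local martingale with $M_0=0$. Write $\langle M\rangle_I$ for the increment of its bracket matrix over an interval $I$. Adjoin an independent standard Brownian motion $W'$ in $H$.

**Proposition 6.** *From $M$ and $W'$ one can construct a continuous martingale $Z$, starting at $0$, such that*
$$\langle Z\rangle_T=T\,\mathrm{Id}\quad\text{almost surely}$$
*and the following holds. Let $0\le\eta\le(4\ell)^{-2}$. On the event*
$$\big\|\Pi_j(\langle M\rangle_{I_i}-t_i\mathrm{Id})\Pi_j\big\|\le\eta t_i+\sqrt{\kappa_jt_i}+\kappa_j\quad\text{for all }i,j,\tag{1}$$
*we have, for all $v\in H$ and an absolute constant $C$,*
$$\langle v\cdot(Z-M)\rangle_T^{1/2}\le C\ell^2\Big(\sqrt T\,\eta|v|+\sum_{j=0}^J\sqrt{\kappa_j}\,|D_jv|\Big).\tag{2}$$

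*Proof.* **Step 1: Cholesky factors.** For positive definite $S$, let $\mathrm{ch}(S)$ be its block Cholesky factor. This is the unique $R$ with $R^\top R=S$, with $RV_j\subset V_j$ for all $j$, and with symmetric positive definite diagonal blocks. It is continuous in $S$. Its restriction to $V_j$ is the factor of the compression of $S$ to $V_j$. We claim that
$$e:=\|\Pi_j(S-\mathrm{Id})\Pi_j\|<\frac1{4\ell^2}\quad\Longrightarrow\quad\|(\mathrm{ch}(S)-\mathrm{Id})\Pi_j\|\le2\ell e.\tag{3}$$
Work on $V_j$, assume $e>0$, and put $F=\mathrm{ch}(S)-\mathrm{Id}$. Then
$$F+F^\top=S-\mathrm{Id}-F^\top F,\qquad F=\sum_{k\le j}\big(\Pi_{k-1}+\tfrac12D_k\big)(F+F^\top)D_k .$$
Hence $\|F\|\le\ell(e+\|F\|^2)$. This inequality holds along the whole segment from $\mathrm{Id}$ to $S$, and it excludes the value $\|F\|=2\ell e$. Continuity gives (3).

**Step 2: construction.** Put $\Lambda=16\ell^2$. Let $\pi_i$ be the projection onto the largest $V_j$ with $\Lambda^2\kappa_j\le t_i$, or $0$ if there is none. In particular $\pi_{m+1}=0$. On $I_i$ set
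$$d\tilde M=\pi_i\,dM+(\mathrm{Id}-\pi_i)\,dW',$$
but freeze $\tilde M$ for the rest of $I_i$ if the bracket accumulated within $I_i$ reaches norm $3t_i/2$.

Let $\Gamma_i=\langle\tilde M\rangle_{I_i}/t_i$. Then $0\le\Gamma_i\le\frac32\mathrm{Id}$ and $\Gamma_{m+1}=\mathrm{Id}$. Define
$$B_1=\mathrm{Id},\qquad B_{i+1}=\mathrm{ch}(2\,\mathrm{Id}-\Gamma_i)\,B_i,\qquad dZ=B_i^\top d\tilde M\ \text{ on }I_i .$$
The matrix $B_i$ is known at the start of $I_i$. With $t_0=T$, we have for $i\le m$
$$\langle Z\rangle_{I_i}=t_iB_i^\top\Gamma_iB_i=t_{i-1}B_i^\top B_i-t_iB_{i+1}^\top B_{i+1}.$$
The last block contributes $t_mB_{m+1}^\top B_{m+1}$. The sum telescopes to $T\,\mathrm{Id}$.

**Step 3: the error.** Assume (1). Without freezing,
$$\Gamma_i-\mathrm{Id}=\pi_i\big(\langle M\rangle_{I_i}/t_i-\mathrm{Id}\big)\pi_i.$$
The projection $\Pi_j\pi_i$ is either zero or some $\Pi_k$ with $k\le j$ and $\Lambda^2\kappa_k\le t_i$. Therefore
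$$e_{ij}:=\|\Pi_j(\Gamma_i-\mathrm{Id})\Pi_j\|\le\eta+2\min\big(\sqrt{\kappa_j/t_i},\,1/\Lambda\big)\le3/\Lambda .$$
Since brackets increase, no freezing occurs.

All the Cholesky factors preserve $V_j$, and $\sum_i2\ell e_{ij}<1$. So (3) gives
$$\|(B_i-\mathrm{Id})\Pi_j\|\le\prod_{k<i}(1+2\ell e_{kj})-1\le4\ell\sum_{k<i}e_{kj}\le C\ell\big(i\eta+\sqrt{\kappa_j/t_i}\big).$$
Let $v\in V_j$. Since $\sum_ii^2t_i\le CT$,
$$\langle v\cdot(Z-\tilde M)\rangle_T\le\tfrac32\sum_it_i|(B_i-\mathrm{Id})v|^2\le C\ell^2(T\eta^2+\ell\kappa_j)|v|^2 .$$

On $I_i$ we have $v\cdot d(M-\tilde M)=v_i\cdot(dM-dW')$, where $v_i=(\mathrm{Id}-\pi_i)v\in V_j$. This vector vanishes unless $t_i<\Lambda^2\kappa_j$. By (1),
$$\langle v\cdot(M-\tilde M)\rangle_T\le4|v|^2\sum_{i:\,t_i<\Lambda^2\kappa_j}(t_i+\kappa_j)\le C\ell^4\kappa_j|v|^2 .$$
For $v\in V_j$, the left side of (2) is thus at most $C(\ell\sqrt T\eta+\ell^2\sqrt{\kappa_j})|v|$. It is a seminorm in $v$, so writing a general $v$ as $\sum_jD_jv$ proves (2). ∎

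The next lemma turns this into a comparison of experiments. Write $\mathcal E$ for the stochastic exponential.

**Lemma 7.** *(a) Suppose $Z_T\sim N(0,T\,\mathrm{Id})$ under $P$, on a standard Borel space, and put $Q_v=\exp(v\cdot Z_T-T|v|^2/2)P$. Then $(Q_v)_{v\in H}$ is exactly equivalent to $(N(Tv,T\,\mathrm{Id}))_{v\in H}$. This applies to the martingale of Proposition 6, for which $Q_v=\mathcal E(v\cdot Z)_TP$.*

*(b) Let $N,N'$ be continuous local martingales starting at $0$, and suppose $P_1=\mathcal E(N)_TP$ and $P_2=\mathcal E(N')_TP$ are probabilities. For every $u>0$,*
$$\|P_1-P_2\|_{TV}\le u+P_1\big(\langle N-N'\rangle_T>u^2\big).$$

*Proof.* (a) The statistic $Z_T$ is sufficient and has law $N(Tv,T\,\mathrm{Id})$ under $Q_v$. One Markov kernel computes $Z_T$, and the other samples from $P(\cdot\mid Z_T)$. In Proposition 6, Novikov's criterion gives $Ee^{v\cdot Z_T}=e^{T|v|^2/2}$, so $Z_T$ is Gaussian.

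(b) Assume $u\le1$. By Girsanov's theorem, $dP_2/dP_1=\mathcal E(R)_T$, where $R=N'-N-\langle N'-N,N\rangle$ is a $P_1$-local martingale with bracket $\langle N-N'\rangle$. The distance equals $E_1(1-\mathcal E(R)_T)_+$. Stop $R$ when its bracket exceeds $u^2$. The stopped exponential has mean one and second moment at most $e^{u^2}$. It contributes at most $\frac12(e^{u^2}-1)^{1/2}\le u$, and the event of stopping contributes at most its probability. ∎

## 3. Proof of Theorem 1

### Standard estimates

Fix $r=\lceil\beta\rceil+1$, and let $P^b_t$ be the transition kernel. The following facts hold uniformly over $\Theta$.

- **(D1)** $c\le\mu_b\le C$ on $A'$.
- **(D2)** $P_t^b(x,S)\le C(t\wedge1)^{-d/2}|S|$ for all $x$, all $t>0$ and all Borel $S\subset A'$.
- **(D3)** $\|P^b_t(x,\cdot)-\mu_b\|_{TV}\le\mathcal V(x)e^{-ct}$, where $\mathcal V$ does not depend on $b$ and $\int\mathcal V\mu_b\le C$.
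- **(D4)** On a cube of side $h$ in $A$, $\mu_b$ is uniformly within $Ch^{\beta+1}$ of a polynomial of degree at most $r$.

For bounded drifts, (D2) follows from Aronson's Gaussian bound [1]. In setting (R), apply that bound between successive crossings of an annulus surrounding $A'$; the expected number of crossings in unit time is bounded.

Aronson's lower bound gives a uniform minorisation on compact sets. In (R), $\exp(a\sqrt{1+|x|^2})$ is a common Lyapunov function for small $a>0$. Harris' theorem [10] then gives (D3). The upper bound in (D1) follows from (D2), and the lower bound from the minorisation. Finally, interior Schauder estimates for $\nabla^2\mu_b=2\operatorname{div}(b\mu_b)$, where $\nabla^2$ is the Laplacian, bound $\mu_b$ on $A$ in the Hölder–Zygmund space of order $\beta+1$. This gives (D4).

Start the diffusions with drifts $b$ and $b_0$ from $\mu_b$ and run them for time $C\log T$. Girsanov's formula, Pinsker's inequality and (D3) yield
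$$\|\mu_b-\mu_{b_0}\|_{TV}\le C\big(\sqrt{\log T}\,\|b-b_0\|_\infty+T^{-1}\big).\tag{4}$$

### Occupation times

**Lemma 8.** *Let $Q\subset A$ be a cube of side $h$, let $|f|\le h^{-d}1_Q$, and put $k=h^{-2\beta_*}\log(e/h)$. Fix $D>0$. For an interval $I$ of length $t\le T$, with probability at least $1-T^{-D}$,*
$$\Big|\int_If(X_s)\,ds-t\int f\mu_b\Big|\le C_D\big(\sqrt{tk}\,\log T+k\log^2T\big).$$

*Proof.* Extend $X$ to a stationary process on $\mathbb R$, with filtration $(\mathcal F_s)$, and take $I=[0,t]$. Put $U_i=\int_{I\cap[i,i+1]}f(X_s)\,ds$. By (D2),
$$\sup_xE_x\int_0^1|f(X_s)|\,ds\le C\int_0^1\min(h^{-d},s^{-d/2})\,ds\le Ck,\qquad \sup_{s\ge1}\big\|P^b_s|f|\big\|_\infty\le C .$$
Let $q=\lceil C'\log T\rceil$. Bound $|U_i|^p$ by $p!$ times an integral over ordered times and apply the Markov property. Using the second bound for the earliest time and the first bound for the others gives
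$$E\big[|U_i|^p\mid\mathcal F_{i-q}\big]\le C\,p!\,(Ck)^{p-1}.$$

Along each residue class modulo $q+1$, the variables $U_i-E[U_i\mid\mathcal F_{i-q}]$ are martingale differences. Their conditional moment generating functions are at most $e^{Ck\lambda^2}$ for $|\lambda|\le c/k$. By Chernoff's bound, with probability at least $1-T^{-D}/2$, all $q+1$ sums are bounded in absolute value by
$$C_D\big(\sqrt{(t/q+1)k\log T}+k\log T\big).$$
Their total has the claimed order.

By (D3) applied to $P_1^bf$,
$$E\big|E[U_i\mid\mathcal F_{i-q}]-EU_i\big|\le Ce^{-cq}.$$
For $C'$ large, Markov's inequality bounds the sum of these remainders by $1$ with probability at least $1-T^{-D}/2$. ∎

Let $V_j$ be the space of $\mathbb R^d$-valued functions that vanish off $A$ and are polynomials of degree at most $r$ on each dyadic cube of side $2^{-j}$. On such a cube $Q$, $|v|^2$ is a combination of boundedly many rescaled monomials, with coefficients at most $C|Q|^{-1}\int_Q|v|^2$. Apply Lemma 8 to these monomials and take a union bound. For $J=O(\log T)$ and
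$$\kappa_j=C\,2^{2j\beta_*}\log^3T,$$
we obtain, with probability at least $1-T^{-2}$,
$$\Big|\int_I|v(X_s)|^2ds-t\int|v|^2\mu_b\Big|\le\big(\sqrt{\kappa_jt}+\kappa_j\big)\int|v|^2\mu_{b_0}\tag{5}$$
simultaneously for all $j\le J$, $v\in V_j$ and $b_0\in\Theta$. Uniformity in $b_0$ follows from (D1).

Orthogonal projection onto $V_j$, for any weight bounded above and below, acts cube by cube. It is uniformly bounded in supremum norm, by equivalence of norms on polynomials. Taylor's formula therefore gives
$$\|g-\Pi_jg\|_\infty\le C2^{-j\beta}\|g\|_{C^\beta}\quad\text{on }A.\tag{6}$$

### Replacing a path by white noise

We prove a conditional form of Theorem 1, which is needed for globalisation. Theorem 1 is the case where $S$ is constant and $\hat b=b_0$.

**Proposition 9.** *Let $\beta,\varepsilon,\eta,\rho$ be as in Theorem 1, and let $b$ range over a subset of $\Theta$. Suppose we observe $(S,X)$, where $X$ is the stationary path on $[0,T]$ and $S$ is conditionally independent of $X$ given $X_0$. Suppose $\hat b(S)$ takes finitely many values in $\Theta$ and $P_b(b\notin U(\hat b,\varepsilon,\eta))\le p$ for all $b$.*

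*Then this experiment is within $C(\rho+p)$ of observing $S$, $X_0$ and $G_T(\mu_{\hat b})$ with independent noise. If $S$ and $X$ are independent, $X_0$ may be omitted.*

*Proof.* Take $J=\lceil\beta^{-1}\log_2T\rceil$, so that $\ell\le C\log T$. Since $\rho\ge\eta\log^5T$, we may assume $\eta\le(4\ell)^{-2}$; otherwise the bound is trivial.

Condition on $S$ and on $X_0=x$, and write $b_0=\hat b(S)$. Let $P=P^x_{b_0}$ be the path law with drift $b_0$ started at $x$. Equip $H=V_J$ with the inner product of $L^2(\mu_{b_0})$. For bounded $g$ put
$$M_t^g=\int_0^tg(X_s)\cdot\big(dX_s-b_0(X_s)\,ds\big).$$
Define the $H$-valued martingale $M$ by $v\cdot M=M^v$, and construct $Z$ by Proposition 6. The construction does not involve $b$.

Put $\theta=b-b_0$ and $v=\Pi_J\theta$. Then $P_b^x=\mathcal E(M^\theta)_TP$, and $\|\theta-v\|_\infty\le C/T$ by (6). By Lemma 7(a), the experiment $(Q_v)$ is exactly equivalent to observing
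$$\sqrt{\mu_{b_0}}\,(b_0+v)+T^{-1/2}\xi.$$
This is within $CT^{-1/2}$ of $G_T(\mu_{b_0})$.

Let $\Omega_b$ be the event that (5) holds on every block $I_i$. It does not depend on $b_0$, and $P_b(\Omega_b^c)\le C/T$. Suppose $b\in U(b_0,\varepsilon,\eta)$. Then $\Omega_b$ implies (1). Also $|D_jv|\le C\min(\varepsilon,2^{-j\beta})$ by (6), so
$$2^{j\beta_*}|D_jv|\le C\varepsilon^{1-\beta_*/\beta}.$$
Thus (2) gives $\langle M^\theta-v\cdot Z\rangle_T^{1/2}\le C\rho$ on $\Omega_b$. With $W'$ adjoined to $P_b^x$, Lemma 7(b) yields
$$\|P_b^x-Q_v\|_{TV}\le C\rho+P_b^x(\Omega_b^c).$$

Integrating over $(S,X_0)$ proves the first claim. The kernels are measurable: $b_0$ takes finitely many values, and for each value the reverse kernel is a regular conditional law given $(X_0,Z_T)$.

If $S$ and $X$ are independent, we can simulate $X_0$ from $\mu_{\hat b}$. By (4) this costs at most $C\rho+p$. ∎

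## 4. Proof of Theorem 2

A path of length $T$ misses most cubes of side $h$ when $Th^{d-2}$ is small, whereas a Gaussian shift gives a little information about every cube. As in [4], we detect the difference with a Bayes problem on a hypercube.

**Lemma 10.** *For every $K\ge1$ there is $\tau_0>0$ such that the following holds for fixed $a,\tau\in(0,\tau_0]$. Consider experiments $\mathcal P_N=(\Lambda_\omega P)$ indexed by $\omega\in\{-1,1\}^N\cup\{0\}$, with $\Lambda_0=1$ and $N\to\infty$. Suppose there are random variables $S_k$, with $s_k=ES_k^2$, such that*
$$K^{-1}a^2\le Ns_k\le Ka^2,\qquad \Big\|\Lambda_\omega-1-\sum_k\omega_kS_k\Big\|_{L^2(P)}\le Ka^2,\qquad P(S_k\ne0)\le K\tau.\tag{7}$$

*(a) Let $\mathcal G_N$ be Gaussian shifts with $m_0=0$ and, uniformly in $\omega,\omega'$,*
$$\langle m_\omega,m_{\omega'}\rangle=\sum_ks_k'\omega_k\omega_k'+o(1),\qquad K^{-1}a^2\le Ns'_k\le Ka^2.\tag{8}$$
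*Then $\liminf\delta(\mathcal P_N,\mathcal G_N)>0$.*

*(b) Suppose also that, uniformly in $\omega,\omega'$,*
$$E\sqrt{\Lambda_\omega\Lambda_{\omega'}}=\exp\Big(-\tfrac18\sum_ks_k(\omega_k-\omega'_k)^2\Big)+o(1).\tag{9}$$
*Then the distance from $\mathcal P_N$ to the class of all Gaussian shifts has a positive lower limit.*

*Proof.* (a) Constants in this proof depend only on $K$. Give $\omega$ the uniform prior on $\{-1,1\}^N$. A decision $z\in\{-1,1\}^N$ earns the gain $u=\sin(z\cdot\omega/\sqrt N)$. Averaging over $\omega$,
$$E_\omega u=0,\qquad E_\omega[u\,\omega_k]=\gamma_Nz_k,\qquad \gamma_N=\sin(N^{-1/2})\cos^{N-1}(N^{-1/2})\asymp N^{-1/2}.$$
By (7) and Cauchy–Schwarz, every rule in $\mathcal P_N$ has expected gain at most
$$\gamma_N\sum_kE|S_k|+Ka^2\le C(a\sqrt\tau+a^2).\tag{10}$$

For $\mathcal G_N$, use the Walsh expansion $m_\omega=\sum_B\hat m_B\prod_{k\in B}\omega_k$ on $\{-1,1\}^N$. Average (8) over independent pairs $(\omega_k,\omega_k')$ of uniform signs with correlations $y_k\in[0,1]$. Uniformly in $y$,
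$$F(y):=\sum_B\|\hat m_B\|^2\prod_{k\in B}y_k=\sum_ks'_ky_k+o(1).$$
At constant vectors $y$, this gives $F(0)=o(1)$ and $F(0)-2F(\frac12)+F(1)=o(1)$. Hence
$$\sum_{|B|\ne1}\|\hat m_B\|^2=o(1).$$
Taking $y\in\{0,1\}^N$ then gives $\sum_k\big|\|\hat m_{\{k\}}\|^2-s_k'\big|=o(1)$. By Cauchy–Schwarz,
$$\sum_k\|\hat m_{\{k\}}\|\ge\sum_k\sqrt{s_k'}-o(\sqrt N)\ge ca\sqrt N .$$

Let $Y$ be the Gaussian observation. Its likelihood ratio against $\omega=0$ is $1+\sum_k\omega_kY(\hat m_{\{k\}})$ plus a remainder. Under the null law and the uniform prior, that remainder has $L^2$ norm at most $Ca^2+o(1)$. The rule $z_k=\operatorname{sign}Y(\hat m_{\{k\}})$ therefore gains at least
$$\gamma_N\sqrt{2/\pi}\sum_k\|\hat m_{\{k\}}\|-Ca^2-o(1)\ge ca-Ca^2-o(1).$$
For $\tau_0$ small, this exceeds (10) by at least $ca/2-o(1)$. Since $|u|\le1$, the difference is at most $2\delta(\mathcal P_N,\mathcal G_N)$.

(b) Suppose $\Delta(\mathcal P_N,\mathcal G_N)\to0$ along a subsequence, and translate so that $m_0=0$. The Hellinger affinity increases under Markov kernels and is uniformly continuous in total variation. So the Gaussian affinities $\exp(-\|m_\omega-m_{\omega'}\|^2/8)$ agree with (9) up to a uniform $o(1)$. Taking logarithms and polarising gives (8) with $s'=s$, which contradicts (a). ∎

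**Application to the diffusion.** Put $h^{-1}=\lceil(T/\tau)^{1/(d-2)}\rceil$. Divide $A$ into $N=h^{-d}$ cubes $Q_k$ with lower corners $x_k$. Fix a nonzero $\varphi\in C_c^\infty((0,1)^d)$ with $|\varphi|,|\nabla\varphi|\le1$. Let $\Theta_T$ consist of the drifts
$$b_\omega=b_0+\sum_k\omega_kg_k,\qquad g_k(x)=aT^{-1/2}(\nabla\varphi)\big((x-x_k)/h\big).$$
Since $\beta\le(d-2)/2$, the perturbation has $C^\beta$ norm at most $CaT^{-1/2}h^{-\beta}\le Ca\tau^{-1/2}$. Thus $\Theta_T\subset\Theta$ if $a$ is small given $\tau$.

The perturbation is $\nabla\phi$ with $|\phi|\le hT^{-1/2}$. If $b_0$ is a gradient, then $\mu_{b_\omega}\propto e^{2\phi}\mu_{b_0}$, which gives the stated inclusion.

By (4), we may replace every initial law by $\mu_{b_0}$ at cost $o(1)$. Under $P=P_{b_0}$, put $S_k=\int_0^Tg_k(X_t)\cdot dW_t$. Then $Ns_k\asymp a^2$ by (D1). The likelihood ratio $\Lambda_\omega$ is the stochastic exponential of a martingale with terminal value $\sum_k\omega_kS_k$ and bracket at most $a^2$. The identity $\mathcal E(R)-1-R=\int(\mathcal E(R)-1)\,dR$ and Itô's isometry give the second condition in (7).

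After hitting $Q_k$, the process stays within distance $h$ of the hitting point for time $h^2$ with conditional probability at least $c$. Writing $3Q_k$ for the concentric cube of side $3h$,
$$ch^2\,P(X\text{ hits }Q_k\text{ by time }T)\le E\int_0^{T+1}1_{3Q_k}(X_t)\,dt\le CTh^d .$$
Thus $P(S_k\ne0)\le CTh^{d-2}\le C\tau$. So (7) holds with $K$ independent of $a$ and $\tau$.

Finally, defining $\Lambda_{(\omega+\omega')/2}$ by the same exponential formula,
$$\sqrt{\Lambda_\omega\Lambda_{\omega'}}=\Lambda_{(\omega+\omega')/2}\exp\Big(-\tfrac18\int_0^T|b_\omega-b_{\omega'}|^2(X_t)\,dt\Big).$$
The first factor has mean one and bounded second moment. The integral has mean $\sum_ks_k(\omega_k-\omega_k')^2$. Its integrand is at most $4/T$, so its variance is $O(1/T)$ by (D3). This proves (9).

Choose first $\tau$ and then $a$ small. Lemma 10(b) gives the first claim of Theorem 2. After centring and scaling, $G_T(w_0)$ satisfies (8) with $K$ depending on $w_0$, so Lemma 10(a) gives the last claim. ∎

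For $d\ge4$ the perturbations have $C^1$ norm at most $Ca\tau^{-1/2}$. The counterexample can then be placed inside the strongly convex class of [6]. For $d=3$ it uses nonconvex potentials.

## 5. Proof of Theorem 3

Define a metric on $\Theta$ by
$$\mathsf d(b,b')=\varepsilon_T^{-1}\|b-b'\|_\infty+\eta_T^{-1}\sup_A|\mu_b-\mu_{b'}|.$$
By (D1), $b\in U(b',\varepsilon_T,\eta_T)$ whenever $\mathsf d(b,b')$ is sufficiently small. By the Arzelà–Ascoli theorem, $\Theta$ has a finite $T^{-1}$-net for $\mathsf d$.

### A pilot from a path

Fix $a\in(0,1]$ and observe $X$ on $[0,aT]$. Choose $h=2^{-j}\asymp h_T$. Let $(\psi_k)$ be a Lebesgue-orthonormal basis of the scalar piecewise polynomials at level $j$, with each $\psi_k$ supported in one cube. Put
$$\tilde\mu=\frac1{aT}\sum_k\psi_k\int_0^{aT}\psi_k(X_t)\,dt,\qquad \tilde q=\frac1{aT}\sum_k\psi_k\int_0^{aT}\psi_k(X_t)\,dX_t .$$
Lemma 8 applies to constant multiples of $h^{-d/2}\psi_k$, of the components of $h^{-d/2}\psi_kb$, and of $\psi_k^2$. In particular, the martingales $\int\psi_k(X)\,dW$ have brackets at most $CT$ with high probability. They are therefore $O(\sqrt{T\log T})$, by the exponential martingale inequality.

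Together with (D4), (6) and a union bound, this gives, with probability at least $1-C/T$,
$$\sup_A|\tilde\mu-\mu_b|\le C\big(h^{\beta+1}+T^{-1/2}h^{-\beta_*}\log^{3/2}T\big)\le C\eta_T/\sqrt{\log T},$$
$$\sup_A|\tilde q-b\mu_b|\le C\big(h^\beta+(Th^d)^{-1/2}\log^{3/2}T\big)\le C\varepsilon_T/\sqrt{\log T}.$$
Let $\tilde b$ be the net point $b'$ that minimises
$$\eta_T^{-1}\sup_A|\tilde\mu-\mu_{b'}|+\varepsilon_T^{-1}\sup_A|\tilde q-b'\mu_{b'}|.$$
Since $\eta_T\le\varepsilon_T$, on this event
$$\mathsf d(\tilde b,b)\le\gamma:=C/\sqrt{\log T}.\tag{11}$$
Hence $\tilde b$ is a pilot.

By (D1), the uniform law on $A$ is at most $C\mu_b$. So (5) and (11) also hold with probability at least $1-C/T$ when $X_0$ is uniform on $A$.

### A pilot from white noise

We simulate a short diffusion path from $G_T(w_0)$. Start all paths uniformly on $A$. Fix any $b_0\in\Theta$ and define $P$ and $M$ as in Proposition 9, now on $[0,aT]$. This time give $H=V_J$ the Lebesgue inner product, with $2^J\asymp T^{1/(\beta+\beta_*)}$. Because $\beta>\beta_*$,
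$$\kappa_J=o(T),\qquad \sqrt T\,2^{-J\beta}\le Cr_T .$$

Let $\sigma$ be the first time at which $\|\langle M\rangle\|=w_0T$, capped at $aT$. For $a$ small, (5) gives $P_b(\sigma<aT)\le C/T$. Following [6], take an independent standard Gaussian vector $\zeta$ and set
$$Z=M_\sigma+\big(w_0T\,\mathrm{Id}-\langle M\rangle_\sigma\big)^{1/2}\zeta,\qquad Q_v=\exp\big(v\cdot Z-w_0T|v|^2/2\big)P .$$
Integrating out $\zeta$ shows that the path marginal of $Q_v$ is the probability $\mathcal E(v\cdot M)_\sigma P$. In particular, $Z\sim N(0,w_0T\,\mathrm{Id})$ under $P$.

Take $v=\Pi_J(b-b_0)$. From $Y^0$ we can compute a vector with law $N(w_0Tv,w_0T\,\mathrm{Id})$. By Lemma 7(a), we can therefore generate a draw from $Q_v$. By Lemma 7(b) and (6), its path marginal is within $Cr_T$ of the path law with drift $b$. Applying $\tilde b$ to the simulated path gives a randomised estimator that satisfies (11) with probability at least $1-Cr_T$.

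To remove the randomisation, let $\hat b$ be a net point whose $2\gamma$-ball has the largest mass under the conditional law of $\tilde b$ given $Y^0$. By Markov's inequality, with probability at least $1-Cr_T$ the $\gamma$-ball around $b$ has conditional mass above $1/2$. That ball is then contained in the $2\gamma$-ball of some net point, so the selected ball also has mass above $1/2$. The two balls meet, and $\mathsf d(\hat b,b)\le3\gamma$. Thus $\hat b$ is a pilot.

### Globalisation

We use two elementary facts.

- **(G1)** By sufficiency, independent observations of $G_T(w)$ and $G_T(w')$ are together exactly equivalent to $G_T(w+w')$.
- **(G2)** If $\|b-b_0\|_\infty\le\varepsilon$, adding $(\sqrt{w'}-\sqrt w)b_0$ turns $G_T(w)$ into $G_T(w')$ with error at most $\sqrt T\varepsilon\|\sqrt w-\sqrt{w'}\|_\infty$. This operation is invertible.

Let $X'$ be the first half of the path, and let $\tilde b$ be a pilot computed from $X'$.

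1. By Proposition 9 with $S=X'$, replace the second half of the path by $G_T(\mu_{\tilde b}/2)$.
2. By (G1), split this into $Y^0$ from $G_T(w_0)$ and an observation of $G_T(\mu_{\tilde b}/2-w_0)$. Here $Y^0$ is independent of $X'$. Compute $\hat b=\hat b(Y^0)$.
3. By (G2), conditionally on $(X',Y^0)$, change the weight $\mu_{\tilde b}/2-w_0$ to $\mu_{\hat b}/2-w_0$. Both weights are at least $w_0$, so the cost is at most $C(\sqrt T\varepsilon_T\eta_T+r_T)$.
4. Now $X'$ is independent of all the other observations. By Proposition 9, replace it by $G_T(\mu_{\hat b}/2)$.
5. By (G1), merge the last two white noise observations into $G_T(\mu_{\hat b}-w_0)$.

The result is $\mathcal H_T$. Each step changes the experiment by at most $Cr_T\log^9T$ in Le Cam distance. ∎

## 6. Proof of Theorem 4

We first represent $\mu_b$ by a regenerating Markov chain that uses $b$ only through coin flips, in the spirit of Nummelin's splitting [12]. We then take square roots of its path probabilities and add Nash spirals [11] to obtain the required metric. Write $\lambda$ for Lebesgue measure on the torus.

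### A jump chain with invariant law $\mu_b$

Put $B=L+1$ and $\Lambda=4dB$. Let $R$ be exponential with rate $\Lambda$, and let $U$ be independent of $R$ and uniform on the unit sphere. For $|v|\le dB$ define a Markov kernel on the torus by
$$K_vf(x)=E\big[f(x+RU)\,(1+2v\cdot U/\Lambda)\big].$$

Take $f(x)=e^{\mathrm ik\cdot x}$ with $k\in2\pi\mathbb Z^d\setminus\{0\}$, and put $y=k\cdot U/\Lambda$. Averaging over $R$ produces the factor $(1+\mathrm iy)/(1+y^2)$. By symmetry,
$$E\frac{Uy}{1+y^2}=\frac{\Lambda k}{|k|^2}\,E\frac{y^2}{1+y^2}.$$
The terms odd in $U$ vanish, and therefore
$$K_vf-f=c_k\big(-\tfrac12|k|^2+\mathrm iv\cdot k\big)f,\qquad c_k=\frac2{|k|^2}\,E\frac{y^2}{1+y^2}.$$
For $v=b(x)$, the right side is $c_k$ times the diffusion generator applied to $f$, and so has $\mu_b$-integral zero. Hence $\mu_b$ is invariant for the kernel $K_{b(x)}(x,\cdot)$.

The factor $1+2v\cdot U/\Lambda$ is at least $1/2$, and the density of $RU$ is bounded below on bounded sets. So $K_v(x,\cdot)\ge\alpha\lambda$ for some $\alpha\in(0,1)$ depending only on $d$ and $L$.

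For $z=(i,\sigma)\in\{1,\dots,d\}\times\{-1,1\}$, define a Markov kernel $R_z$ and probabilities $p_z(v)$ by
$$K_{\sigma dBe_i}=\alpha\lambda+(1-\alpha)R_z,\qquad p_z(v)=\frac{1+\sigma v_i/B}{2d}.$$
Since $K_v$ is affine in $v$, we have $K_v=\alpha\lambda+(1-\alpha)\sum_zp_z(v)R_z$ for $|v|\le L$. Put $R^b(x,\cdot)=\sum_zp_z(b(x))R_z(x,\cdot)$. Iterating the invariance equation gives
$$\mu_b=\alpha\sum_{k\ge1}(1-\alpha)^{k-1}\lambda(R^b)^{k-1}.\tag{12}$$

### The embedding

For $s\in\{3/4,1\}$ and $|u|\le L$, put
$$F_s(u)=\int_0^u\Big(d\cdot s-\frac1{4(B^2-t^2)}\Big)^{1/2}dt .$$
The expression under the root is at least $1/2$. For $z=(i,\sigma)$, define
$$\gamma^s_z(v)=\sqrt{p_z(v)}\,\big(\cos F_s(v_i),\ \sin F_s(v_i)\big)\in\mathbb R^2 .$$
Differentiation gives
$$\sum_\sigma|\partial_i\gamma^s_{(i,\sigma)}|^2=\frac1{4d(B^2-v_i^2)}+\frac{F_s'(v_i)^2}d=s.$$
Thus, for $g\in\mathbb R^d$,
$$\sum_z|\gamma_z^s|^2=1,\qquad \sum_z\gamma_z^s\cdot D\gamma_z^s\,g=0,\qquad \sum_z|D\gamma_z^s\,g|^2=s|g|^2.\tag{13}$$

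On sequences $(x_1,z_1,\dots,x_n,z_n)$, let $\nu_n$ be the measure
$$\lambda(dx_1)\,R_{z_1}(x_1,dx_2)\cdots R_{z_{n-1}}(x_{n-1},dx_n),$$
with counting measure in the $z_k$. It does not depend on $b$. With $s_1=3/4$ and $s_k=1$ for $k\ge2$, define
$$\Psi_n(b)=\bigotimes_{k=1}^n\gamma_{z_k}^{s_k}(b(x_k))\in L^2\big(\nu_n;(\mathbb R^2)^{\otimes n}\big).$$
Finally, with $w_0=\alpha/4$, set
$$\Psi=\bigoplus_{n\ge1}\alpha(1-\alpha)^{(n-1)/2}\Psi_n,\qquad \Phi(b)=\big(\sqrt{w_0}\,b,\ \Psi(b)\big).$$

The derivative $D\Psi_n(b)g$ is a sum of $n$ terms. Integrate from the last coordinate backwards and use (13). This shows that the terms are orthogonal, and that the $k$th has squared norm $s_k\int|g|^2\,d\big(\lambda(R^b)^{k-1}\big)$. Since $\sum_{n\ge k}\alpha^2(1-\alpha)^{n-1}=\alpha(1-\alpha)^{k-1}$, (12) gives
$$\|D\Psi(b)g\|^2=\int|g|^2(\mu_b-w_0).\tag{14}$$
This proves the identity for $\Phi$.

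The $p_z$ are bounded below, so each of the $n^2$ terms of $D^2\Psi_n(b)[g,g]$ has pointwise norm at most $C\|g\|_\infty^2|\Psi_n(b)|$. Also $\|\Psi_n(b)\|=1$. The geometric weights therefore justify termwise differentiation and give
$$\|\Psi(b)-\Psi(b_0)-D\Psi(b_0)(b-b_0)\|\le C\|b-b_0\|_\infty^2 .\tag{15}$$

### Equivalence

By (12), $\mu_b\ge4w_0$, so Theorem 3 applies. The first component of $\Phi(b)+T^{-1/2}\xi$ is $G_T(w_0)$ and supplies a pilot $\hat b$. By (15), replacing the mean of the second component by $\Psi(\hat b)+D\Psi(\hat b)(b-\hat b)$ costs at most $C(\sqrt T\varepsilon_T^2+r_T)$.

Gaussian shifts with isometric sets of means are equivalent. So by (14), given $\hat b$, the linearised second component is exactly equivalent to $G_T(\mu_{\hat b}-w_0)$. We have obtained $\mathcal H_T$. The total error is at most $C(\sqrt T\varepsilon_T^2+r_T\log^9T)$, and its first term dominates because $\beta_*<d/2$. ∎

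## 7. Proof of Theorem 5

Let $\beta>d/2$ and $\varepsilon=n^{-\beta/(2\beta+d)}\log n$. Fix $f_0\in\mathcal F$, and first restrict to $\|f-f_0\|_\infty\le\varepsilon$. Then $\theta=f/f_0-1$ has bounded $C^\beta$ norm, $\int\theta f_0=0$, and $\|\theta\|_\infty\le C\varepsilon\le1/2$.

### Brownian representation

Under $P$, let $W$ be a real Brownian motion on $[0,n]$, with filtration $(\mathcal F_t)$. Choose a Borel map $F$ such that $X_i=F(W_i-W_{i-1})$ has density $f_0$. Put
$$P_f=\prod_{i=1}^n\big(1+\theta(X_i)\big)\,P.$$
Under $P_f$ the $X_i$ are i.i.d. with density $f$, and they are sufficient. So $(P_f)$ is exactly equivalent to the sample. The unit-time pieces of $W$ remain i.i.d. under $P_f$.

For bounded $g$ with $\int gf_0=0$, put
$$M_t^g=E\Big[\sum_ig(X_i)\,\Big|\,\mathcal F_t\Big].$$
This martingale is continuous because the filtration is Brownian. On $[i-1,i]$ let $y_t=M^\theta_t-M^\theta_{i-1}$, so that $|y_t|\le\|\theta\|_\infty$. The density process of $P_f$ on this interval is $(1+y_t)\prod_{k<i}(1+\theta(X_k))$. Hence $P_f=\mathcal E(N)_nP$, where
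$$N=\int\frac{dM^\theta}{1+y},\qquad \langle N-M^\theta\rangle_n\le4\|\theta\|_\infty^2\langle M^\theta\rangle_n.\tag{16}$$

### Concentration of the brackets

Let $\psi$ be a vector of $f_0$-centred functions with $|\psi|^2\le K$, and put $\Gamma_i=\langle M^\psi\rangle_{[i-1,i]}$. For $t\le1$,
$$E\big[\operatorname{tr}\langle M^\psi\rangle_{[t,1]}\mid\mathcal F_t\big]=E\big[|M_1^\psi|^2-|M_t^\psi|^2\mid\mathcal F_t\big]\le K .$$
Integration over ordered times (the energy inequality) gives $E(\operatorname{tr}\Gamma_i)^p\le p!\,K^p$. Since $1+\theta\le2$,
$$E_f\exp\big(\operatorname{tr}\Gamma_i/(2K)\big)\le4.\tag{17}$$
For scalar $g$, independence and (17) give
$$P_f\big(\langle M^g\rangle_n>Cn\|g\|_\infty^2\big)\le e^{-n}.\tag{18}$$

Let $V_j\subset L^2(f_0)$ now consist of the $f_0$-centred scalar piecewise polynomials at level $j$. Take $J=\lceil\beta^{-1}\log_2n\rceil$. Constants are piecewise polynomials, so (6) remains valid for centred functions.

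An orthonormal basis $\psi$ of $V_j$ satisfies $|\psi|^2\le K=C2^{jd}$. For this basis, $E\Gamma_i=\mathrm{Id}$. Since $\Gamma_i\ge0$ and $E_f\Gamma_i=E[(1+\theta(X_i))\Gamma_i]$,
$$\|E_f\Gamma_i-\mathrm{Id}\|\le\|\theta\|_\infty .$$

We use the matrix Bernstein inequality [16]. It states that independent centred symmetric $D\times D$ matrices $Y_i$, with $\|Y_i\|\le R$ and $\|\sum_iEY_i^2\|\le\sigma^2$, satisfy
$$P\Big(\Big\|\sum_iY_i\Big\|\ge x\Big)\le2D\exp\Big(-\frac{x^2}{2\sigma^2+2Rx/3}\Big).$$
Set $\Gamma_i$ to zero when its trace exceeds $R=CK\log n$. By (17), this changes some $\Gamma_i$ with probability at most $n^{-3}$, and it changes each mean by at most $K/n$. For a sum of $t$ centred truncated terms we can take $\sigma^2=2Rt$. The dimension is polynomial in $n$.

Consequently, for an interval $I$ of length $t$, with $P_f$-probability at least $1-n^{-2}$,
$$\|\langle M^\psi\rangle_I-t\,\mathrm{Id}\|\le t\|\theta\|_\infty+C\big(\sqrt{Kt}\,\log n+K\log^2n\big).$$
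Non-integer endpoints are handled by monotonicity of the bracket. Define $M$ by $v\cdot M=M^v$ for $v\in V_J$. Then (1) holds with probability at least $1-C/n$, for $T=n$, $\eta=C\varepsilon$ and $\kappa_j=C2^{jd}\log^2n$.

### Local and global equivalence

Construct $Z$ by Proposition 6 and put $v=\Pi_J\theta$. Then $\|\theta-v\|_\infty\le C/n$ and $|D_jv|\le C\min(\varepsilon,2^{-j\beta})$. Combine (2) and (16) with (18), applied to $g=\theta$ and to $g=\theta-v$. With $P_f$-probability at least $1-C/n$,
$$\langle N-v\cdot Z\rangle_n^{1/2}\le C\big(\sqrt n\,\varepsilon^2\log^2n+\varepsilon^{1-d/(2\beta)}\log^4n\big)\le Cn^{-\frac{\beta-d/2}{2\beta+d}}\log^5n .$$
By Lemma 7, a bound of the same order holds for the distance between the local experiment and the observation
$$2\sqrt{f_0}+\sqrt{f_0}\,v+n^{-1/2}\xi.$$
Its mean differs from $2\sqrt f=2\sqrt{f_0}\sqrt{1+\theta}$ by $O(\varepsilon^2)$. Replacing the mean by $2\sqrt f$ costs at most $C\sqrt n\,\varepsilon^2$. This proves the local bound, uniformly in $f_0$.

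Each of the two global experiments splits into two independent parts, of sizes $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$. In each part there is an estimator with finitely many values in $\mathcal F$ and supremum error at most $\varepsilon$, with probability at least $1-C/n$. To obtain it, project the data onto piecewise polynomials at scale $n^{-1/(2\beta+d)}$ and use Bernstein's inequality or the Gaussian tail bound. In the white noise model, convert the estimate of $2\sqrt f$ into one of $f$. Then round to a finite net of $\mathcal F$.

Use the first half of the sample to choose $f_0$, and replace the second half by white noise. Then use that white noise to choose $f_0$, and replace the first half. This proves the global bound.

### Failure for $\beta\le d/2$

Put $h^{-1}=\lceil(n/\tau)^{1/d}\rceil$ and divide the cube as in Section 4. Fix a nonzero $\varphi\in C_c^\infty((0,1)^d)$ with $\int\varphi=0$ and $|\varphi|\le1$. Set
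$$f_\omega=1+\sum_k\omega_kg_k,\qquad g_k(x)=an^{-1/2}\varphi\big((x-x_k)/h\big),\qquad S_k=\sum_ig_k(X_i).$$
The perturbation has $C^\beta$ norm at most $Ca\tau^{-1/2}$, so $f_\omega\in\mathcal F$ if $a$ is small given $\tau$.

Under the uniform law, $s:=Ns_k=a^2\|\varphi\|_2^2$ and $P(S_k\ne0)\le nh^d\le\tau$. By orthogonality,
$$\Big\|\Lambda_\omega-1-\sum_k\omega_kS_k\Big\|_2^2\le(1+s/n)^n-1-s\le s^2 .$$
This gives (7). Uniformly in $\omega,\omega'$,
$$\int\sqrt{f_\omega f_{\omega'}}=1-\tfrac18\|f_\omega-f_{\omega'}\|_2^2+O(n^{-3/2}),$$
and taking $n$th powers gives (9). Lemma 10(b) completes the proof. ∎

## References

1. D. G. Aronson, Non-negative solutions of linear parabolic equations. *Ann. Scuola Norm. Sup. Pisa* 22 (1968).
2. L. D. Brown, A. V. Carter, M. G. Low and C.-H. Zhang, Equivalence theory for density estimation, Poisson processes and Gaussian white noise with drift. *Ann. Statist.* 32 (2004).
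3. L. D. Brown and M. G. Low, Asymptotic equivalence of nonparametric regression and white noise. *Ann. Statist.* 24 (1996).
4. L. D. Brown and C.-H. Zhang, Asymptotic nonequivalence of nonparametric experiments when the smoothness index is 1/2. *Ann. Statist.* 26 (1998).
5. A. Dalalyan and M. Reiß, Asymptotic statistical equivalence for scalar ergodic diffusions. *Probab. Theory Related Fields* 134 (2006).
6. A. Dalalyan and M. Reiß, Asymptotic statistical equivalence for ergodic diffusions: the multidimensional case. *Probab. Theory Related Fields* 137 (2007); arXiv:math/0505053.
7. S. Delattre and M. Hoffmann, Asymptotic equivalence for a null recurrent diffusion. *Bernoulli* 8 (2002).
8. R. Eldan, D. Mikulincer and A. Zhai, The CLT in high dimensions: quantitative bounds via martingale embedding. *Ann. Probab.* 48 (2020).
9. I. G. Grama and M. H. Neumann, Asymptotic equivalence of nonparametric autoregression and nonparametric regression. *Ann. Statist.* 34 (2006).
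10. M. Hairer and J. C. Mattingly, Yet another look at Harris' ergodic theorem for Markov chains. In *Seminar on Stochastic Analysis, Random Fields and Applications VI*, Birkhäuser (2011).
11. J. Nash, $C^1$ isometric imbeddings. *Ann. of Math.* 60 (1954).
12. E. Nummelin, A splitting technique for Harris recurrent Markov chains. *Z. Wahrsch. Verw. Gebiete* 43 (1978).
13. M. Nussbaum, Asymptotic equivalence of density estimation and Gaussian white noise. *Ann. Statist.* 24 (1996).
14. K. Ray and J. Schmidt-Hieber, The Le Cam distance between density estimation, Poisson processes and Gaussian white noise. *Math. Stat. Learn.* 1 (2018); arXiv:1608.01824.
15. M. Reiß, Asymptotic equivalence for nonparametric regression with multivariate and random design. *Ann. Statist.* 36 (2008); arXiv:math/0607342.
16. J. A. Tropp, User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.* 12 (2012).
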